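\documentclass[a4paper,11pt]{article}
\usepackage{amssymb,amsmath,amsthm,enumerate,hyperref}
\usepackage[margin=1in]{geometry}

\newtheorem*{mainthrm}{Theorem}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{cor}[thrm]{Corollary}
\newtheorem{lem}[thrm]{Lemma}
\newtheorem{prop}[thrm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thrm]{Definition}
\newtheorem{rem}[thrm]{Remark}

\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbQ}{\mathbb Q}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbC}{\mathbb C}
\newcommand{\bbT}{\mathbb T}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\m}{^{-1}}
\newcommand{\e}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\newcommand{\rk}{\mathrm{rk}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aff}{Aff}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Cyl}{Cyl}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\begin{center}
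{\bf\Large Finite classifiable $C^*$-algebras as\\[1mm] untwisted partial crossed products}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove that every unital stably finite classifiable $C^*$-algebra is the crossed product of a commutative $C^*$-algebra by a free minimal partial action of one fixed locally solvable group. No twisting partial $2$-cocycle is needed, whatever the torsion in $K$-theory. In particular, each of these algebras is the $C^*$-algebra of a principal \'etale groupoid.
\end{abstract}

\section*{Introduction}

A partial action of a group $G$ on a compact space $X$ gives rise to a $C^*$-algebra $C(X)\rtimes G$. Once an algebra is recognized to be of this form, its ideals, traces and $K$-groups can be studied through a dynamical system. This programme was started by R.~Exel in~\cite{E-1}. It was carried out for the Bunce--Deddens algebras in~\cite{E-2}, for AF-algebras in~\cite{E-3}, for Cuntz--Krieger algebras in~\cite{EL}, and later for many other families (see the book~\cite{Ebook} and the survey~\cite{D}).

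The construction admits a twisting~\cite{E0}, that is, a family of invertible multipliers subject to a partial form of the $2$-cocycle identity. M.~Dokuchaev and M.~Khrypchenko~\cite{DK} built the cohomology theory whose $2$-cocycles are the twistings of a unital partial action on a commutative ring. Two questions lie behind this line of work. Which algebras are partial crossed products of commutative algebras? And for which of them is the cohomological ingredient indispensable?

In general it is indispensable. The $C^*$-algebra of a groupoid, and hence an untwisted crossed product $C(X)\rtimes G$, is isomorphic to its opposite algebra, while there are twisted groupoid algebras which are not~\cite{BS}. The natural place to expect a positive answer is the class of {\it classifiable} $C^*$-algebras. These are the simple, separable, nuclear ones which absorb the Jiang--Su algebra $\cZ$ tensorially and satisfy the universal coefficient theorem (UCT). They are determined by $K$-theory and traces~\cite{GLN,EGLN,TWW,CETWW,CGSTW}, and they are either purely infinite or stably finite.

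The purely infinite ones have untwisted groupoid models by~\cite{Sp} and~\cite{CFH}. For the stably finite ones the strongest general result known to us is due to X.~Li~\cite{Li}. He realized all of them by twisted \'etale groupoids, and in the unital case he could dispense with the twist when $K_0$ is torsion-free. Whether the twist can always be avoided was left open (see~\cite{STW} for the surrounding problems). As for partial crossed products, R.~Deeley, I.~Putnam and K.~Strung~\cite{DPS1,DPS2} obtained $\cZ$, and then algebras with several special types of invariant, by breaking the orbits of a minimal homeomorphism. We answer both questions for all unital stably finite classifiable algebras.

\begin{mainthrm}
There is a countable, torsion-free, locally solvable group $G$ with the following property. For every unital, stably finite, classifiable $C^*$-algebra $D$ there is a free minimal partial action $\theta$ of $G$ on a compact metrizable space $X$ such that
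\[
 D\cong C(X)\rtimes_\theta G .
\]
\end{mainthrm}

As far as we know, the existence of a partial crossed product structure is new even when $K_0(D)$ is torsion-free, and even if one allows a twisting. We do not treat the non-unital case, and our spaces $X$ need not be finite-dimensional.

The algebra is built as an inductive limit, following the pattern of G.~Elliott's range theorem~\cite{Ell}. Simplicity comes from point evaluations, as in K.~Goodearl's algebras~\cite{Go}, and the cylinders we use generalize the dimension drop algebras of X.~Jiang and H.~Su~\cite{JS}. Two obstacles have to be overcome.

The first obstacle is torsion. The usual connecting maps move free classes into the torsion subgroup of $K_0$ by means of line bundles, and this is the origin of the twist in~\cite{Li}. We replace line bundles by translations along infinite orbits, so that torsion classes become differences of clopen sets. The second obstacle is that all connecting maps must respect a grading by $G$, which rules out the usual paths of unitaries. We therefore never deform a representation. Each stage is kept intact, as one end of a cylinder, inside the next stage, and the other end corrects the $K$-theory and the traces.

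The article is structured in the following way. Section~\ref{sec-notions} introduces the group and a few operations on partial actions. In Section~\ref{sec-torsion} we construct the blocks which carry the torsion (Proposition~\ref{prop-blocks}). Section~\ref{sec-enlarge} contains the three inductive steps. In Section~\ref{sec-limit} we pass to the limit and realize every possible invariant (Theorem~\ref{thrm-range}). The classification theorem is used only in Section~\ref{sec-twist}, where we deduce the main result and its consequences for twistings.

\section{The notions}\label{sec-notions}

Let $G$ be a countable group and $X$ a compact metrizable space. A {\it partial action} $\theta$ of $G$ on $X$ consists of open sets $X_g$ and homeomorphisms $\theta_g:X_{g\m}\to X_g$, $g\in G$, such that $\theta_1=\id_X$ and $\theta_{gh}$ extends $\theta_g\theta_h$. It is {\it free} if $\theta_g(x)=x$ implies $g=1$, and {\it minimal} if $X$ has no non-trivial closed invariant subsets. We also write $\theta_g$ for the induced isomorphism $C_0(X_{g\m})\to C_0(X_g)$. The full crossed product $C(X)\rtimes_\theta G$ is the closed span of the elements $f\delta_g$, $f\in C_0(X_g)$, with
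\[
 (f\delta_g)(f'\delta_h)=\theta_g(\theta_{g\m}(f)f')\delta_{gh},\qquad (f\delta_g)^*=\theta_{g\m}(\bar f)\delta_{g\m}.
\]
We call $C(X)=C(X)\delta_1$ its {\it coefficient algebra}. The following facts will be used.
\begin{enumerate}[(P1)]
 \item The crossed product is the $C^*$-algebra of the \'etale groupoid $\{(g,x)\mid x\in X_{g\m}\}$; see~\cite{Ab}.
 \item For a closed invariant $C\subseteq X$, restriction is a surjection $C(X)\rtimes G\to C(C)\rtimes G$ with kernel $C_0(X\setminus C)\rtimes G$; see~\cite[Chapter 22]{Ebook}.
 \item If $G$ is amenable, then the crossed product is nuclear, and its canonical expectation onto $C(X)$ is faithful~\cite[Chapters 17, 20, 25]{Ebook}. It satisfies the UCT, as does every nuclear reduced $C^*$-algebra of a twisted, second countable, Hausdorff, \'etale groupoid~\cite{BL}.
\end{enumerate}

We now fix the acting group. Let $W_0$ be the direct product of the group of affine maps $x\mapsto ax+b$ of $\bbQ$, $a>0$, and an infinite cyclic group $\langle\eta\rangle$. Denote by $\gamma$ the translation by $1$ and by $\mu_r$ the multiplication by $r$, so that $\mu_r\m\gamma^r\mu_r=\gamma$ for each positive integer $r$. Define the restricted wreath products
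\[
 W_{n+1}=W_n\wr\langle\xi_n\rangle,\qquad \langle\xi_n\rangle\cong\bbZ,
\]
identify $W_n$ with the zeroth coordinate of the base group, and put $W=\bigcup_nW_n$. This group is countable, torsion-free and locally solvable, hence amenable. The element $\zeta_n=\xi_n\gamma\xi_n\m$ centralizes $W_n$, and $\langle\zeta_n\rangle\cap W_n=1$.

\begin{defn}\label{defn-model}
A {\it model} over $X$ is a crossed product $A=C(X)\rtimes_\theta W$, considered together with $\theta$, which is {\it supported} by some $W_n$. Here $A$ is said to be supported by a subgroup $H$ if $X_g=\emptyset$ for $g\notin H$. We put
\[
 A_g^+=\{f\delta_g\mid f\in C_0(X_g),\ f\ge0\}
\]
and say that the elements of $A_g^+$ have {\it degree} $g$. A {\it morphism} of models is a $*$-homomorphism $\varphi:A\to B$, not necessarily unital, such that $\varphi(A_g^+)\subseteq B_g^+$ for all $g\in W$.
\end{defn}

\begin{rem}\label{rem-morphisms}
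The morphisms of models are exactly the maps $f\delta_g\mapsto\varphi(f)\delta_g$, where $\varphi$ is a $*$-homomorphism of the coefficient algebras and a morphism of partial actions in the sense of~\cite[Section 1]{DK}. The latter means that $\varphi$ maps $C_0(X_g)$ into the corresponding ideal and intertwines the maps $\theta_g$.
\end{rem}
\noindent Indeed, if $f\ge0$ and $\varphi(f\delta_g)=f'\delta_g$ with $f'\ge0$, then multiplying by the adjoint gives $\varphi(f)^2=(f')^2$, so $f'=\varphi(f)$. Equivariance follows by taking adjoints. The converse is the functoriality of the crossed product.

Every $C(X)$, in particular $\bbC$, is a model supported by the trivial group. If $A$ and $B$ are models, then so are $A\oplus B$ and $C([0,1],A)$. So is the {\it corner} $cAc$ cut by a projection $c$ of the coefficient algebra, which corresponds to the restriction of $\theta$ to a clopen set. The inclusion of a corner and the quotient maps in (P2) are morphisms.

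\begin{lem}\label{lem-amplification}
Let $A$ be a model over $X$ supported by $H$, let $S$ be a finite set, and let $\ell:S\to W$ be such that the cosets $H\ell(s)$ are pairwise distinct. Then $M_S(A)$ is a model over $S\times X$, and $M_S(A)^+_g$ consists of the matrices $(a_{st})$ with $a_{st}\in A^+_{\ell(s)g\ell(t)\m}$.
\end{lem}
\begin{proof}
Given $g\in W$ and $t\in S$, there is at most one $s\in S$ such that $h=\ell(s)g\ell(t)\m$ lies in $H$. Let $g$ send $(t,x)$ to $(s,\theta_h(x))$ whenever such an $s$ exists and $x\in X_{h\m}$. This is a partial action, whose groupoid is the product of the groupoid $S\times S$ with that of $\theta$. Now use (P1).
\end{proof}

We call $M_S(A)$ the {\it amplification} of $A$ with {\it positions} $\ell(s)$. Thus, if $a$ has degree $h$, then $ae_{st}$ has degree $\ell(s)\m h\ell(t)$. The isotropy groups of $M_S(A)$ are the conjugates of those of $A$ by the positions. A morphism applied entrywise is a morphism between amplifications with the same positions. We abbreviate $M_S(\bbC)$ to $M_S$.

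\begin{lem}\label{lem-room}
Let $A$ and $B$ be models supported by $W_n$.
\begin{enumerate}[(i)]
 \item Give $M_N(B)$ the positions $\zeta_n,\dots,\zeta_n^N$. If $\varphi_1,\dots,\varphi_N:A\to B$ are morphisms, then so is $\diag(\varphi_1,\dots,\varphi_N):A\to M_N(B)$.
 \item Let $\varphi:A\to B$ be a morphism, possibly zero. For $k=1,\dots,r$ let $\pi_k:A\to M_{S_k}$ be a morphism, where $M_{S_k}$ has positions $\ell_k(s)\in W_n$, and let $c_k$ be a projection of the coefficient algebra of $B$. Put $S=\{0\}\sqcup S_1\sqcup\dots\sqcup S_r$, with positions $1$ and $\xi_n^k\ell_k(s)$, $s\in S_k$. Then
 \[
  A\ni a\mapsto\diag(\varphi(a),\pi_1(a)\otimes c_1,\dots,\pi_r(a)\otimes c_r)\in M_S(B)
 \]
 is a morphism.
\end{enumerate}
\end{lem}
\begin{proof}
Item (i) follows from the properties of $\zeta_n$. In (ii) the positions lie in distinct cosets of $W_n$. This is seen by projecting onto $\langle\xi_n\rangle$ and using $\xi_n^kW_n\xi_n^{-k}\cap W_n=1$ for $k\ne0$. For $s,t\in S_k$ the element $c_ke_{st}$ has degree $\ell_k(s)\m\ell_k(t)$, which is the degree of $e_{st}$ in $M_{S_k}$.
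\end{proof}

When applying Lemma~\ref{lem-room} we always take $n$ so large that $W_n$ supports all the models, and contains all the positions, introduced up to that moment.

\begin{defn}\label{defn-tame}
A point $x\in X$ is {\it finite} if it belongs to only finitely many $X_g$. A model is {\it tame} if its partial action is free and its finite points are dense.
\end{defn}

A finite point $x$ has a finite orbit and, as $W$ is torsion-free, a trivial isotropy group. Restriction to this orbit is a surjective morphism $\pi_x:A\to M_S$, where $S=\{g\mid x\in X_{g\m}\}$ and $\ell(g)=g\m$. We denote by $\rk_x:K_0(A)\to\bbZ$ the induced {\it rank functional}, and by $\tau_x=\tr\circ\pi_x$ the corresponding tracial state. Throughout, $\tr$ is the normalized trace.

Direct sums, amplifications and corners of tame models are tame. An amplification or a full corner of $A$ has the same $K$-groups and the same rank functionals as $A$.

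\begin{rem}\label{rem-separating}
If $A$ is tame and $0\ne a\in A$, then $\pi_x(a)\ne0$ for some finite point $x$.
\end{rem}
\noindent For the expectation of $a^*a$ is a non-zero function by (P3), and its value at a finite point $x$ is a diagonal entry of $\pi_x(a^*a)$.

\begin{lem}\label{lem-gluing}
Let $A$ be a model over $X$, let $C\subseteq X$ be closed and invariant, and let $A_C$ be the corresponding quotient. Let $B$ be a model over $Y$ and $\varphi:B\to A_C$ a unital morphism. Then
\[
 A'=\{(a,b)\in A\oplus B\mid a|_C=\varphi(b)\}
\]
is a model, with $(A')^+_g=A'\cap(A^+_g\oplus B^+_g)$. Its space is the disjoint union of the open invariant set $X\setminus C$ and the closed invariant set $Y$, each with its original partial action.
\end{lem}
\begin{proof}
Let $R=\{(f,f')\in C(X)\oplus C(Y)\mid f|_C=\varphi(f')\}$ and $R_g=R\cap(C_0(X_g)\oplus C_0(Y_g))$. By Remark~\ref{rem-morphisms} the componentwise partial action maps $R_{g\m}$ onto $R_g$, so it restricts to a partial action on $R$. Every function in $C_0(X_g\cap C)$ extends to one in $C_0(X_g)$. Hence $R_g$ maps onto $C_0(Y_g)$, with kernel $C_0(X_g\setminus C)$. By (P2), both $R\rtimes W$ and $A'$ are extensions of $B$ by $C_0(X\setminus C)\rtimes W$. The natural map $R\rtimes W\to A'$ is the identity on the ideal and on the quotient, so it is an isomorphism.
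\end{proof}

In particular, for unital morphisms $\alpha:A\to Q$ and $\beta:B\to Q$ the {\it cylinder}
\[
 \Cyl(\alpha,\beta)=\{(a,f,b)\in A\oplus C([0,1],Q)\oplus B\mid f(0)=\alpha(a),\ f(1)=\beta(b)\}
\]
is a model. It is tame if $A$, $B$ and $Q$ are. We call $A$ and $B$ its {\it left} and {\it right ends}. Two morphisms into the ends which agree in $Q$ define a morphism into the cylinder, with constant middle component. There is the Mayer--Vietoris exact sequence
\begin{equation}\label{eq-MV}
 \dots\to K_{i+1}(Q)\to K_i(\Cyl(\alpha,\beta))\to K_i(A)\oplus K_i(B)\xrightarrow{\ \alpha_*-\beta_*\ }K_i(Q)\to\cdots .
\end{equation}
The constant embedding $A\to\Cyl(\alpha,\id)$ is a homotopy inverse of the projection onto $A$. The kernel of the projection of $\Cyl(\alpha,\id)$ onto its right end is the mapping cone $\Cone(\alpha)$.

\section{Torsion classes and clopen sets}\label{sec-torsion}

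In this section we fix a countable abelian group $\Gamma_1$ and a chain $0=T_0\subseteq T_1\subseteq\cdots$ of finite abelian groups with cyclic quotients. Choose $t_j\in T_j$ generating $T_j/T_{j-1}$. Since all $t_i$ have finite order, there are positive integers $r_{ij}$, $1\le i\le j$, such that
\[
 r_{jj}=[T_j:T_{j-1}],\qquad \sum_{i\le j}r_{ij}t_i=0 .
\]
Let $r_n$ be the upper triangular matrix $(r_{ij})_{i,j\le n}$. Comparing orders, we see that the map sending the $j$-th basis vector to $t_j$ induces an isomorphism
\begin{equation}\label{eq-presentation}
 \bbZ^n/r_n\bbZ^n\cong T_n .
\end{equation}

Let $Y=[0,1]^{\bbZ}$. The shift $(y_k)_k\mapsto(y_{k+1})_k$ restricts to a homeomorphism $\{y_0>0\}\to\{y_{-1}>0\}$. Its powers form a partial action of $\langle\gamma\rangle$. Denote by $V$ the resulting model, supported by $\langle\gamma\rangle$.

A sequence having zeros in both negative and non-negative places is a finite point, so the finite points are dense. The constant sequence $\mathbf 1$ is fixed by $\gamma$. Restriction to it is a morphism
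\[
 V\ni v\mapsto v(\mathbf 1)\in C^*(\langle\gamma\rangle)=C(\bbT).
\]
We denote its kernel by $I$, and we write $z=\delta_\gamma\in C(\bbT)$.

\begin{lem}\label{lem-V}
The inclusion $\bbC\to V$ is a homotopy equivalence. Consequently $K_1(I)=0$, and the index map $K_1(C(\bbT))\to K_0(I)$ is an isomorphism.
\end{lem}
\begin{proof}
For $0\le t\le1$ the map $f(y)\mapsto f(ty)$ is a morphism of partial actions. It thus induces a point-norm continuous path of endomorphisms of $V$. For $t=1$ we get the identity. For $t=0$ we get a character followed by the inclusion of $\bbC$, because $\mathbf 0$ lies in no $Y_g$ with $g\ne1$. The rest follows from the six-term exact sequence.
\end{proof}

Fix $n$. For $1\le i\le n$ put $S_i=\{i,\dots,n\}\times\{0,1\}$. Let $m_i(j,\nu)=1$ if $(j,\nu)=(i,1)$, and $m_i(j,\nu)=0$ otherwise. Let $\Lambda_n$ be the direct sum of $n$ copies of $M_2(C(\bbT))$, with matrix units $e^j_{\nu\nu'}$, where $1\le j\le n$ and $\nu,\nu'\in\{0,1\}$. Define unital $*$-homomorphisms $\varphi_i:\Lambda_n\to M_{S_i}(C(\bbT))$ by
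\begin{equation}\label{eq-phi}
 \varphi_i(z^ke^j_{\nu\nu'})=z^{\,m_i(j,\nu)+r_{ij}k-m_i(j,\nu')}\,e_{(j,\nu),(j,\nu')}\qquad(j\ge i),
\end{equation}
and by zero on the summands with $j<i$. In other words, $\varphi_i$ substitutes $z^{r_{ij}}$ for $z$ in the $j$-th summand, and then conjugates by the diagonal unitary with entries $z^{m_i(j,\nu)}$. Put
\[
 L_n=\Big\{(v_1,\dots,v_n,f)\in\bigoplus_{i=1}^nM_{S_i}(V)\oplus\Lambda_n\ \Big|\ v_i(\mathbf 1)=\varphi_i(f)\text{ for all }i\Big\},\qquad L_0=0.
\]

\begin{lem}\label{lem-L-model}
The algebra $L_n$ is a model supported by $W_0$. Its finite points are dense, and its isotropy groups are conjugate in $W_0$ to subgroups of $\langle\gamma\rangle$. Extension by zero is a morphism $L_{n-1}\to L_n$.
\end{lem}
\begin{proof}
Give each $M_2(C(\bbT))$ the positions $\eta^\nu$, so that $z^ke^j_{\nu\nu'}$ has degree $\gamma^k\eta^{\nu'-\nu}$. Give $M_{S_i}(V)$ the positions
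\[
 \ell_i(j,\nu)=\gamma^{m_i(j,\nu)}\mu_{r_{ij}}\eta^{2j+\nu},
\]
which lie in distinct cosets of $\langle\gamma\rangle$. The right-hand side of~\eqref{eq-phi} then has degree
\[
 \mu_{r_{ij}}\m\gamma^{r_{ij}k}\mu_{r_{ij}}\,\eta^{\nu'-\nu}=\gamma^k\eta^{\nu'-\nu}.
\]
So each $\varphi_i$ is a morphism, and Lemma~\ref{lem-gluing} applies. The space of $L_n$ is the quotient of $\bigsqcup_iS_i\times Y$ in which $((j,\nu),\mathbf 1)$ is identified with the point $(j,\nu)$ of the space of $\Lambda_n$. This gives the claims about finite points and isotropy groups. The last claim holds because the positions do not depend on $n$.
\end{proof}

Let $c_{j\nu}\in L_n$ be the projection whose component in $\Lambda_n$ is $e^j_{\nu\nu}$ and whose $i$-th component is the constant matrix $\varphi_i(e^j_{\nu\nu})$. It belongs to the coefficient algebra, and it is preserved by the morphisms $L_n\to L_{n+1}$.

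\begin{lem}\label{lem-L-K}
One has $K_1(L_n)=0$ and $K_0(L_n)\cong\bbZ^n\oplus T_n$. Here the classes $[c_{j0}]$ form a basis of $\bbZ^n$, and $[c_{j0}]-[c_{j1}]=t_j$. The rank functionals of the finite points generate $\Hom(K_0(L_n),\bbZ)$.
\end{lem}
\begin{proof}
Consider the extension
\[
 0\to\bigoplus_iM_{S_i}(I)\to L_n\to\Lambda_n\to0 .
\]
By Lemma~\ref{lem-V} the ideal has $K_1=0$ and $K_0=\bbZ^n$. By naturality the index map $K_1(\Lambda_n)=\bbZ^n\to\bbZ^n$ is the map induced on $K_1$ by $(\varphi_i)_i$, that is, $r_n$. It is injective, so $K_1(L_n)=0$. By~\eqref{eq-presentation} we get an exact sequence
\[
 0\to T_n\to K_0(L_n)\to K_0(\Lambda_n)=\bbZ^n\to0,
\]
and the classes $[c_{j0}]$ lift a basis of $\bbZ^n$.

Choose a contraction $v\in V$ with $v(\mathbf 1)=z$. Then $e^j_{10}$ lifts to $w\in L_n$, whose $i$-th component is $e_{(j,1),(j,0)}$ for $i<j$, is $ve_{(j,1),(j,0)}$ for $i=j$, and is zero for $i>j$. The column with entries $w$ and $(c_{j0}-w^*w)^{1/2}$ is a partial isometry with source $c_{j0}$. Its range projection agrees with $\diag(c_{j1},0)$ outside the $j$-th component. In that component it is a copy of
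\[
 p=\begin{pmatrix}vv^*&v(1-v^*v)^{1/2}\\(1-v^*v)^{1/2}v^*&1-v^*v\end{pmatrix}.
\]
Now $[p]-[\diag(1,0)]\in K_0(I)$ is the index of $z$. Therefore $[c_{j0}]-[c_{j1}]$ is the image of the $j$-th basis vector of $K_0$ of the ideal, which is $t_j$.

Finally, $S_i\times\{\mathbf 0\}$ is an orbit of finite points. Its rank functional takes the value $1$ on $[c_{j0}]$ if $j\ge i$, and $0$ otherwise. These values form a unimodular matrix.
\end{proof}

The partial action behind $L_n$ is not free. To remedy this we use the following result~\cite{DPS1}.

\begin{thrm}[Deeley, Putnam, Strung]\label{thrm-DPS}
There is a minimal homeomorphism $\psi_0$ of an infinite compact metrizable space $P_0$ such that $\bbC\to C(P_0)$ induces an isomorphism in $K$-theory, and such that the crossed product by the partial action of $\bbZ$ generated by the restriction of $\psi_0$ to the complement of a point is isomorphic to $\cZ$.
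\end{thrm}

Let $P$ be the coinduced $W_0$-space. It consists of the maps $f:W_0\to P_0$ with $f(\gamma g)=\psi_0(f(g))$, and $W_0$ acts by right translations. It is a countable product of copies of $P_0$. So $\bbC\to C(P)$ is an isomorphism in $K$-theory, by the K\"unneth formula and continuity. Evaluation at $1$ intertwines $\gamma$ with $\psi_0$, which has no periodic points. Hence no conjugate of $\gamma^k$, $k\ne0$, has a fixed point in $P$.

For a model $A$ over $X$ supported by $W_0$, denote by $A^P$ the model over $X\times P$ given by the diagonal partial action with domains $X_g\times P$. This construction is functorial, and there is a natural morphism $A\to A^P$.

\begin{lem}\label{lem-free}
The model $L_n^P$ is tame, and $L_n\to L_n^P$ is an isomorphism in $K$-theory.
\end{lem}
\begin{proof}
Tameness follows from Lemma~\ref{lem-L-model}. The algebra $L_n$ is a pullback, along a surjection, of sums of amplifications of $V$ and $C(\bbT)$. The algebra $L_n^P$ is the corresponding pullback of the models $(\,\cdot\,)^P$. The change of variables $(s,x,p)\mapsto(s,x,\ell(s)p)$ identifies $M_S(A)^P$ with $M_S(A^P)$. By the Mayer--Vietoris sequence and the five lemma, it is therefore enough to consider $V\to V^P$ and $C(\bbT)\to C(P)\rtimes\langle\gamma\rangle$. For the first map, the homotopy of Lemma~\ref{lem-V} shows that $C(P)\to V^P$ is a homotopy equivalence. For the second, use the naturality of the Pimsner--Voiculescu sequence.
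\end{proof}

There is a separable commutative $C^*$-algebra with $K_0=0$ and $K_1=\Gamma_1$ (see~\cite[Section 23.10]{Bl}). Let $C(\Omega)$ be its unitization, and put $E_n=L_n^P\oplus C(\Omega)$. The lemmas above give the following.

\begin{prop}\label{prop-blocks}
There are tame models $E_n$, $n\ge0$, supported by $W_0$, and morphisms $E_{n-1}\to E_n$, such that:
\begin{enumerate}[(i)]
 \item $K_0(E_n)\cong\bbZ^{n+1}\oplus T_n$ and $K_1(E_n)\cong\Gamma_1$, and the morphisms induce the inclusions $T_{n-1}\subseteq T_n$ and the identity of $\Gamma_1$;
 \item $K_0(E_n)$ is generated by the classes of projections of the coefficient algebra;
 \item the rank functionals of the finite points generate $\Hom(K_0(E_n),\bbZ)$;
 \item $E_0=C(\Omega)$ and $K_0(E_0)=\bbZ[1]$.
\end{enumerate}
\end{prop}

\begin{defn}\label{defn-target}
A {\it target of level} $m$ is a full corner of an amplification $M_S(E_m)$ whose positions lie in distinct cosets of $W_0$. We identify its $K$-groups with those of $E_m$.
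\end{defn}

An amplification of a target formed as in Lemma~\ref{lem-room} is again a target of the same level. Indeed, the positions of an iterated amplification are the products $\ell(s)\ell'(s')$. They lie in distinct cosets of $W_0$, since the $\ell'(s')$ lie in distinct cosets of a group containing $W_0$ and $\ell(S)$.

\section{Three ways to enlarge a model}\label{sec-enlarge}

\begin{defn}\label{defn-invariant}
An {\it invariant} is a tuple $(\Gamma_0,u,\Gamma_1,\Delta,\rho)$, where $\Gamma_0$ and $\Gamma_1$ are countable abelian groups, $u\in\Gamma_0$, $\Delta$ is a non-empty metrizable Choquet simplex, and $\rho$ is a homomorphism from $\Gamma_0$ to the space $\Aff\Delta$ of continuous real affine functions, with $\rho(u)=1$.
\end{defn}

A separable unital $C^*$-algebra $D$ having a tracial state has the invariant
\[
 (K_0(D),[1],K_1(D),T(D),\rho_D),
\]
where $T(D)$ is the simplex of tracial states and $\rho_D$ is the pairing.

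Fix an invariant. Enumerate $\Gamma_0=\{g_1,g_2,\dots\}$, with repetitions allowed, and put $H_n=\langle u,g_1,\dots,g_n\rangle$. This group has rank at most $n+1$. Let $T_n$ be its torsion subgroup. Then $T_0=0$, and $T_n/T_{n-1}$ embeds into the cyclic group $H_n/H_{n-1}$. So Proposition~\ref{prop-blocks} applies to this chain and to $\Gamma_1$.

\begin{defn}\label{defn-approx}
Let $H\subseteq\Gamma_0$ be a finitely generated subgroup which contains $u$ and has torsion subgroup $T_m$. An {\it approximation of type} $(H,m)$ is a tame model $A$ with the following data and properties.
\begin{enumerate}[({A}1)]
 \item An identification $K_0(A)=H$ under which $[1]=u$.
 \item The rank functionals of the finite points generate $\Hom(H,\bbZ)$.
 \item A unital morphism $\omega$ from $A$ to a target of level $m$, such that $\omega_*$ is the identity on $T_m$ and $\omega_*:K_1(A)\to\Gamma_1$ is surjective with finite kernel. This kernel is denoted by $J(A)$.
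 \item A finite set $O$ of finite points and strictly positive functions $p_x\in\Aff\Delta$, $x\in O$, such that the functionals $\rk_x$, $x\in O$, span $\Hom(H,\bbR)$, and
 \[
  \sum_{x\in O}\frac{\rk_x(y)}{\rk_x(u)}\,p_x=\rho(y)\qquad(y\in H).
 \]
\end{enumerate}
\end{defn}

Taking $y=u$ gives $\sum_xp_x=1$. Thus we have a continuous affine map
\[
 \Theta_A:\Delta\to T(A),\qquad\Theta_A(\delta)=\sum_{x\in O}p_x(\delta)\tau_x,
\]
and $\Theta_A(\delta)$ induces the functional $y\mapsto\rho(y)(\delta)$ on $K_0(A)$.

\begin{defn}
An {\it enlargement} is an injective unital morphism $\iota:A\to A'$ of approximations which induces an inclusion of subgroups of $\Gamma_0$ on $K_0$ and satisfies $\omega'_*\iota_*=\omega_*$ on $K_1$. It is {\it exact} if $\Theta_{A'}(\delta)\circ\iota=\Theta_A(\delta)$ for all $\delta\in\Delta$.
\end{defn}

Our first step adds a free generator to $K_0$.

\begin{prop}\label{prop-free}
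Let $A$ be an approximation of type $(H,m)$, and let $g\in\Gamma_0$ have infinite order modulo $H$. Then $A$ has an exact enlargement of type $(H\oplus\bbZ g,m)$.
\end{prop}
\begin{proof}
Adding a multiple of $u$ to $g$, we may assume that $\rho(g)$ is strictly positive. Pick $x\in O$, write $\pi_x:A\to M_S$, and choose $N\ge2$ such that $p_x-|S|\rho(g)/N$ is strictly positive. By Lemma~\ref{lem-room}(i) there are unital morphisms
\begin{align*}
 \alpha&:A\oplus M_S\to M_N(M_S),&\alpha(a,b)&=\diag(\pi_x(a),\dots,\pi_x(a),b),\\
 \beta&:M_S\to M_N(M_S),&\beta(b)&=\diag(b,\dots,b).
\end{align*}
Put $A'=\Cyl(\alpha,\beta)$. Let $\iota(a)$ have the components $(a,\pi_x(a))$ and $\pi_x(a)$ at the two ends. By~\eqref{eq-MV} the projection $A'\to A$ is an isomorphism on $K_1$, and
\[
 K_0(A')=\{(y,k,l)\in H\oplus\bbZ\oplus\bbZ\mid(N-1)\rk_x(y)+k=Nl\}=\iota_*(H)\oplus\bbZ(0,N,1).
\]
We identify $(0,N,1)$ with $g$. Define $\omega'$ as the projection onto $A$ followed by $\omega$. This gives (A1) and (A3).

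The finite points of $A$ are finite points of $A'$, and their rank functionals vanish on $g$. Let $x'$ and $x''$ be points of the copies of $M_S$ at the left and right ends, respectively. Their rank functionals agree with $\rk_x$ on $H$ and take the values $N$ and $1$ on $g$. This gives (A2). For (A4) add $x'$ to $O$, put $p_{x'}=|S|\rho(g)/N$, and replace $p_x$ by $p_x-p_{x'}$. Since $\tau_{x'}\circ\iota=\tau_x$, the enlargement is exact.
\end{proof}

The second step passes to an overgroup of finite index, which may have more torsion and need not split in a compatible way. It creates a finite excess in $K_1$, but it destroys the previous one.

\begin{prop}\label{prop-index}
Let $A$ be an approximation of type $(H,m)$, and let $n\ge m$ be such that $H$ is a subgroup of finite index in $H_n$. Then there is an exact enlargement $\iota:A\to A'$ of type $(H_n,n)$ with $\iota_*(J(A))=0$.
\end{prop}
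\begin{proof}
Put $d=[H_n:H]$, $d'=|J(A)|$ and $N=2dd'$.

{\it The construction.} Let $B\subseteq M_S(E_m)$ be the target of $\omega$. Choose finite points $x_1,\dots,x_s$ whose rank functionals generate $\Hom(H,\bbZ)$, and form the unital morphism
\[
 \varphi=(\omega,\pi_{x_1},\dots,\pi_{x_s}):A\to B_1=B\oplus\pi_{x_1}(A)\oplus\dots\oplus\pi_{x_s}(A).
\]
The group $K_0(B_1)$ is finitely generated, with torsion subgroup $T_m$. The map $\varphi_*:H\to K_0(B_1)$ is the identity on $T_m$ and is split injective modulo torsion. So it is injective with free cokernel, and it has a left inverse $\sigma$. As $H_n$ has rank at most $n+1$, we can also choose a homomorphism $\beta_0:H_n\to K_0(E_n)$ which is the identity on $T_n$ and is split injective modulo torsion.

Let $\kappa_0:B_1\to M_S(E_n)$ be the projection onto $B$ followed by the morphism induced by $E_m\to E_n$. The homomorphism $\beta_0\sigma-\kappa_{0*}$ on $K_0(B_1)$ vanishes on the torsion. By Proposition~\ref{prop-blocks}(ii) and (iii) it is therefore a finite sum
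\[
 \sum_kn_k\,\rk_{y_k}(\,\cdot\,)\,[c_k],
\]
where $n_k\in\bbZ$, the $y_k$ are finite points of $B_1$, and the $c_k$ are projections of the coefficient algebra of $M_S(E_n)$. Include one further term with $c_k=1$ and $n_k=0$. Then replace each $n_k$ by a positive integer congruent to it modulo $dN$.

By Lemma~\ref{lem-room}(ii), the direct sum $\kappa$ of $\kappa_0$ and of $n_k$ copies of each $\pi_{y_k}\otimes c_k$ is a morphism from $B_1$ to an amplification of $M_S(E_n)$. The projection $\kappa(1)$ is full, thanks to the extra term, so it cuts out a target $B'$ of level $n$. On $K_0$ we have
\begin{equation}\label{eq-kappa}
 \kappa_*=\beta_0\sigma+dNh,
\end{equation}
where $h$ vanishes on the torsion. On $K_1$ we have $\kappa_*=\kappa_{0*}$. Put $\psi=\kappa\varphi:A\to B'$. Thus $\psi_*=\omega_*$ on $K_1$. Using the positions of Lemma~\ref{lem-room}(i), define
\[
 A'=\{(a,f,b)\in M_N(A)\oplus C([0,1],M_N(B'))\oplus B'\mid f(0)=\psi(a),\ f(1)=b\otimes1_N\}.
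\]
Let $\iota(a)$ have the components $a\otimes1_N$ and $\psi(a)$ at the two ends, and let $\omega':A'\to B'$ be the projection. Then $\omega'\iota=\psi$.

{\it The group $K_0$.} Define $\beta:H_n\to K_0(B')$ by
\[
 \beta(y)=\beta_0(y)+Nh\varphi_*(dy).
\]
By~\eqref{eq-kappa} it extends $\psi_*$. It is the identity on $T_n$ and is congruent to $\beta_0$ modulo $N$. Let bars denote the passage to quotients by torsion, and let $r$ be a left inverse of $\bar\beta_0$. Then $r\bar\beta\equiv\id\pmod N$. Since $N\ge2$, the determinant of $r\bar\beta$ is non-zero, so $\beta$ is injective.

Moreover, $Nb\in\beta(H_n)$ implies $b\in\beta(H_n)$. For if $Nb=\beta(y)$, then $\bar y\equiv r\bar\beta(\bar y)\equiv0\pmod N$. So $y=Ny'+t$ with $t\in T_n$, and $b-\beta(y')$ lies in the torsion subgroup $\beta(T_n)$.

Since $\psi_*$ is surjective on $K_1$, the sequence~\eqref{eq-MV} gives
\[
 K_0(A')=\{(y,b)\in H\oplus K_0(B')\mid\psi_*(y)=Nb\}.
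\]
The two properties of $\beta$ just proved show that $g\mapsto(Ng,\beta(g))$ is an isomorphism of $H_n$ onto this group. Under it, $\iota_*$ becomes the inclusion $H\subseteq H_n$, and $\omega'_*$ becomes $\beta$. This gives (A1) and the first part of (A3).

{\it The group $K_1$.} By~\eqref{eq-MV} there is an exact sequence
\[
 0\to\frac{K_0(B')}{\psi_*(H)+NK_0(B')}\to K_1(A')\to\{(y,b)\in K_1(A)\oplus\Gamma_1\mid\omega_*(y)=Nb\}\to0 .
\]
The group on the left is finite. Hence $\omega'_*:K_1(A')\to\Gamma_1$ is surjective with finite kernel, and (A3) is proved.

Now let $y\in J(A)$. Then $\varphi_*(y)=0$, so $y$ lifts to $y_1\in K_1(\Cone(\varphi))$. Denote by $\partial$ the connecting maps of the cones. Since $d'y=0$, we have $d'y_1=\partial b_1$ for some $b_1\in K_0(B_1)$. Let $y_2\in K_1(\Cone(\psi))$ be the image of $y_1$ under the map induced by $\kappa$. It lifts $y$, and $d'y_2=\partial\kappa_*(b_1)$.

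By~\eqref{eq-kappa}, the element $\kappa_*(b_1)$ is congruent to $\psi_*(\sigma(b_1))$ modulo $dN$, hence modulo $d'$. As $\partial\psi_*=0$, it follows that $d'y_2=d'\partial b$ for some $b\in K_0(B')$. So $y_3=y_2-\partial b$ is a lift of $y$ with $d'y_3=0$.

The morphism $\iota$ is the composition of the homotopy equivalence $A\to\Cyl(\psi,\id)$ with the map
\[
 (a,f,b)\mapsto(a\otimes1_N,f\otimes1_N,b).
\]
On $\Cone(\psi)$ this map is the diagonal embedding into the ideal $M_N(\Cone(\psi))$ of $A'$. Therefore $\iota_*(y)$ is the image of $Ny_3=0$.

{\it The finite points.} A finite point $x$ of $A$ gives a finite point of the left end, with rank functional $g\mapsto\rk_x(Ng)$. By (A2) for $A$, the group generated by these functionals contains $N\Hom(H_n,\bbZ)$. The finite points of the right end generate $\Hom(K_0(B'),\bbZ)\circ\beta$, which maps onto $\Hom(H_n,\bbZ)$ modulo $N$ because $r\bar\beta\equiv\id$. This proves (A2).

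For (A4) take the points of the left end given by $O$, with the same functions $p_x$. The required identity for $g\in H_n$ is the old identity for $Ng\in H$, divided by $N$. The enlargement is clearly exact.
\end{proof}

For the third step we recall a theorem of A.~Lazar and J.~Lindenstrauss~\cite{LL}: every metrizable Choquet simplex is an inverse limit of finite-dimensional simplices with surjective affine bonding maps. Pulling back barycentric coordinates, and mixing them with a small constant, we get the following. Given finitely many $f\in\Aff\Delta$ and $\e'>0$, there are points $\delta_j\in\Delta$ and strictly positive $r_j\in\Aff\Delta$, finite in number, such that $\sum_jr_j=1$ and
\begin{equation}\label{eq-LL}
 \Big\|f-\sum_jf(\delta_j)r_j\Big\|<\e'
\end{equation}
for each of the given $f$.

\begin{lem}\label{lem-simplex}
Let $O$ be a finite set, and let $\Sigma\subseteq\bbR^O$ be the set of probability vectors with strictly positive entries. Let $p:\Delta\to\Sigma$ be continuous and affine, let $h\in\Aff\Delta$ with $\|h\|\le1$, and let $\e>0$. Then there are rational vectors $w_1,\dots,w_l\in\Sigma$ spanning $\bbR^O$, strictly positive $q_1,\dots,q_l\in\Aff\Delta$, and numbers $h_1,\dots,h_l\in[-1,1]$, such that:
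\begin{enumerate}[(i)]
 \item $\sum_iq_iw_i=p$;
 \item each $w_i$ is within $\e$ of $p(\Delta)$ in the $\ell^1$-norm;
 \item $\|h-\sum_ih_iq_i\|\le\e$.
\end{enumerate}
\end{lem}
\begin{proof}
Choose a basis of $\bbR^O$ consisting of rational vectors $v_x\in\Sigma$, $x\in O$, lying within $\e$ of $p(\Delta)$. Let $v$ be their barycentre. Take $0<c<\min(\e/2,1)$ so small that $\tilde p=(p-cv)/(1-c)$ has values in $\Sigma$ and is uniformly within $\e/2$ of $p$.

For $0<\e'<\e/2$, apply~\eqref{eq-LL} to $h$ and to the coordinates of $\tilde p$. Choose rational vectors $u_j\in\Sigma$ within $\e'$ of $\tilde p(\delta_j)$. Write
\[
 p-(1-c)\sum_jr_ju_j=\sum_{x\in O}s_xv_x,\qquad s_x\in\Aff\Delta .
\]
The left-hand side tends uniformly to $cv$ as $\e'\to0$. So for small $\e'$ all $s_x$ are strictly positive. Now let the triples $(w_i,q_i,h_i)$ run through the triples $(u_j,(1-c)r_j,h(\delta_j))$ and $(v_x,s_x,0)$.
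\end{proof}

\begin{prop}\label{prop-simple}
Let $A$ be an approximation of type $(H,m)$, let $0\ne a_0\in A$, let $h\in\Aff\Delta$ with $\|h\|\le1$, and let $\e>0$. Then there is an enlargement $\iota:A\to A'$ of the same type such that:
\begin{enumerate}[(i)]
 \item $\iota(a_0)$ generates $A'$ as an ideal;
 \item $\|\Theta_{A'}(\delta)\circ\iota-\Theta_A(\delta)\|\le\e$ for all $\delta\in\Delta$;
 \item for every $\tau\in T(A')$ there is $\delta\in\Delta$ with $\|\tau\circ\iota-\Theta_A(\delta)\|\le3\e$;
 \item there is a self-adjoint $b\in A'$ with $\|b\|\le1$ and $|\Theta_{A'}(\delta)(b)-h(\delta)|\le\e$ for all $\delta\in\Delta$.
\end{enumerate}
\end{prop}
\begin{proof}
By Remark~\ref{rem-separating} there is a finite point $x_0$ with $\pi_{x_0}(a_0)\ne0$. We first arrange that $x_0\in O$. If it is not there, write $\tau_{x_0}=\sum_{x\in O}a_x\tau_x$ on $K_0(A)$, with $a_x\in\bbR$. Add $x_0$ to $O$ with a small constant function $p_{x_0}=c>0$, and replace each $p_x$ by $p_x-ca_x$. For small $c$ this preserves (A4) and changes $\Theta_A$ into a map $\Theta$ with $\|\Theta(\delta)-\Theta_A(\delta)\|\le\e$ for all $\delta$.

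Apply Lemma~\ref{lem-simplex} to $p=(p_x)_{x\in O}$. Choose an integer $k\ge2/\e$ such that all the numbers $kw_{ix}/\rk_x(u)$ are integers. Let $\pi_i$ be the direct sum of the representations $\pi_x$ with these multiplicities. By Lemma~\ref{lem-room}(ii), applied with $B=\bbC$ and $\varphi=0$, it is a unital morphism from $A$ to a matrix model of size $k$. We have
\[
 \tr\circ\pi_i=\sum_{x\in O}w_{ix}\tau_x,\qquad\pi_i(a_0)\ne0 .
\]
Denote by $F$ the direct sum of these $l$ matrix models, and put $\pi=(\pi_1,\dots,\pi_l):A\to F$. By Lemma~\ref{lem-room}(ii) again, with the same positions in both cases, we have unital morphisms
\begin{align*}
 \Phi&:A\to M_{k+1}(A),&\Phi(a)&=\diag(a,\pi_1(a)\otimes1_A),\\
 \Phi_F&:F\to M_{k+1}(F),&\Phi_F(b)&=\diag(b,b_1\otimes1_F),
\end{align*}
where $b_1$ is the first component of $b$. They satisfy $\pi\Phi=\Phi_F\pi$, with $\pi$ applied entrywise on the left. Define
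\[
 A'=\{(a,f,b)\in M_{k+1}(A)\oplus C([0,1],M_{k+1}(F))\oplus F\mid f(0)=\pi(a),\ f(1)=\Phi_F(b)\},
\]
and let $\iota(a)$ have the components $\Phi(a)$ and $\pi(a)$ at the two ends.

The kernel of $A'\to F$ is $\mathcal I=M_{k+1}(\Cone(\pi))$. The morphism $\iota$ is the composition of the homotopy equivalence $A\to\Cyl(\pi,\id)$ with the map
\[
 (a,f,b)\mapsto\big(\diag(a,b_1\otimes1),\ \diag(f,b_1\otimes1),\ b\big).
\]
This map is the corner embedding $\Cone(\pi)\to\mathcal I$ on the ideals and the identity of $F$ on the quotients. So $\iota$ is an isomorphism in $K$-theory, and we use it to identify the $K$-groups. This gives (A1).

Let $\omega'$ be the projection onto the left end followed by $\omega$ applied entrywise. Then $\omega'_*\iota_*=\omega_*\Phi_*$. The map $\Phi_*$ is the identity on $K_1$, and on $K_0$ it is $y\mapsto y+\pi_{1*}(y)u$, which is the identity on the torsion. This gives (A3).

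The rank functionals of the finite points of the right end are the $\pi_{i*}$. Those of the left end are $\rk_x+\rk_x(u)\pi_{1*}$, where $x$ is a finite point of $A$. Hence (A2) holds. For (A4) take one point from each summand of the right end, with the functions $q_i$. By Lemma~\ref{lem-simplex}(i) we get (A4) and $\Theta_{A'}(\delta)\circ\iota=\Theta(\delta)$. This proves (ii).

As a multiplier of $\mathcal I$, the element $\iota(a)$ has the form
\begin{equation}\label{eq-multiplier}
 \diag(a',\pi_1(a)\otimes1),\qquad\|a'\|\le\|a\|,
\end{equation}
where $a'$ is a multiplier of $\Cone(\pi)$. For $a=a_0$ this matrix has a non-zero scalar entry. So the ideal generated by $\iota(a_0)$ contains $\mathcal I$. This ideal also maps onto $F$, because all $\pi_i(a_0)$ are non-zero. Thus (i) holds.

Every tracial state of $A'$ is a convex combination of one which factors through $F$ and one which factors through the multiplier algebra of $\mathcal I$. The first restricts on $A$ to a convex combination of the traces $\tr\circ\pi_i$. By~\eqref{eq-multiplier} the second restricts to a trace within $2/(k+1)\le\e$ of $\tr\circ\pi_1$. By Lemma~\ref{lem-simplex}(ii), each $\tr\circ\pi_i$ is within $\e$ of the convex set $\Theta(\Delta)$. This proves (iii).

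Finally, let $b\in A'$ be a self-adjoint contraction lifting $(h_11,\dots,h_l1)\in F$. Then $\Theta_{A'}(\delta)(b)=\sum_ih_iq_i(\delta)$, and (iv) follows from Lemma~\ref{lem-simplex}(iii).
\end{proof}

\section{The range of the invariant}\label{sec-limit}

\begin{thrm}\label{thrm-range}
For every invariant $(\Gamma_0,u,\Gamma_1,\Delta,\rho)$ there is a free minimal partial action of $W$ on a compact metrizable space $X$ such that $C(X)\rtimes W$ is simple and has this invariant.
\end{thrm}
\begin{proof}
Let $(h_n)$ be a sequence in the unit ball of $\Aff\Delta$ all of whose tails are dense in this ball. Fix a bijection $n\mapsto(i(n),k(n))$ from the positive integers onto the pairs $(i,k)$ with $i\ge0$, $k\ge1$, such that $i(n)<n$. We construct approximations $A_n$ of type $(H_n,n)$ and enlargements $A_{n-1}\to A_n$, which we regard as inclusions.

Let $A_0=E_0=C(\Omega)$, with $\omega=\id$, and let $O$ consist of one point $x$ with $p_x=1$. This is an approximation of type $(\bbZ u,0)$.

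Once $A_n$ is constructed, choose a dense sequence $(b_{nk})_k$ among its positive elements of norm one, and put $a_{nk}=(b_{nk}-\frac12)_+\ne0$. Every non-zero closed ideal of $A_n$ contains some $a_{nk}$. Indeed, it contains a positive element of norm one, and so some $b_{nk}$ has norm less than $\frac12$ in the quotient.

We obtain $A_n$ from $A_{n-1}$ in three steps.
\begin{enumerate}
 \item If $H_n/H_{n-1}$ is infinite, apply Proposition~\ref{prop-free} to $g_n$.
 \item In either case, apply Proposition~\ref{prop-index} to reach the type $(H_n,n)$.
 \item Apply Proposition~\ref{prop-simple} to the element $a_{i(n)k(n)}$, the function $h_n$, and $\e=2^{-n}$.
\end{enumerate}
Let $A$ be the inductive limit of the $A_n$.

{\it Simplicity.} A non-zero closed ideal of $A$ meets some $A_i$ non-trivially, so it contains some $a_{ik}$. This element generates a later $A_n$ as an ideal. Hence the ideal contains $1$.

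{\it The partial action.} Let $A_n$ be a model over $X_n$, and let $X=\varprojlim X_n$, with projections $\mathrm{pr}_n$. Put $X_g=\bigcup_n\mathrm{pr}_n\m((X_n)_g)$. By Remark~\ref{rem-morphisms} this union is increasing, and the partial actions on the $X_n$ induce a partial action of $W$ on $X$. It is free, since a point $x\in X_{g\m}$ fixed by $g$ projects to a fixed point of $g$ in $X_n$ for large $n$.

The natural unital homomorphism $A\to C(X)\rtimes W$ has dense range, and it is injective because $A$ is simple. So $A\cong C(X)\rtimes W$. By (P2) the partial action is minimal.

{\it The $K$-groups.} By continuity $K_0(A)=\bigcup_nH_n=\Gamma_0$, and $[1]=u$. The surjections $\omega_*:K_1(A_n)\to\Gamma_1$ are compatible. The kernel $J(A_{n-1})$ vanishes in $K_1(A_n)$ by Proposition~\ref{prop-index}. So $K_1(A)\cong\Gamma_1$.

{\it The traces.} Write $\Theta_n=\Theta_{A_n}$. The first two steps are exact, so Proposition~\ref{prop-simple}(ii) gives
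\[
 \|\Theta_n(\delta)|_{A_{n-1}}-\Theta_{n-1}(\delta)\|\le2^{-n}.
\]
Therefore the limit $\Theta(\delta)=\lim_n\Theta_n(\delta)$ exists on $\bigcup_nA_n$ and extends to a tracial state of $A$. It satisfies
\begin{equation}\label{eq-theta}
 \|\Theta(\delta)|_{A_n}-\Theta_n(\delta)\|\le2^{-n}.
\end{equation}
The map $\Theta:\Delta\to T(A)$ is affine and continuous. By (A4), the trace $\Theta(\delta)$ induces $y\mapsto\rho(y)(\delta)$ on $K_0(A)$.

Let $\tau\in T(A)$. By Proposition~\ref{prop-simple}(iii) and~\eqref{eq-theta}, for each $n$ there is $\delta_n\in\Delta$ such that $\tau-\Theta(\delta_n)$ has norm at most $5\cdot2^{-n}$ on $A_{n-1}$. So $\tau$ belongs to the compact set $\Theta(\Delta)$.

By Proposition~\ref{prop-simple}(iv) and~\eqref{eq-theta}, there are $b_n\in A$ with $|\Theta(\delta)(b_n)-h_n(\delta)|\le2^{1-n}$ for all $\delta$. Thus $\Theta(\delta)=\Theta(\delta')$ implies $|h_n(\delta)-h_n(\delta')|\le2^{2-n}$ for all $n$, whence $\delta=\delta'$. So $\Theta$ is an affine homeomorphism compatible with the pairings.
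\end{proof}

\section{Some consequences for twisted partial actions}\label{sec-twist}

We use the classification theorem in the following form (see~\cite{CGSTW}, and also \cite{GLN,EGLN,TWW,CETWW}). Two unital classifiable $C^*$-algebras which have tracial states are isomorphic whenever their invariants, in the sense of Definition~\ref{defn-invariant}, are isomorphic. We also recall that a unital classifiable algebra is stably finite exactly when it has a tracial state.

Put $G=W\times\bbZ$. This group is countable, torsion-free and locally solvable. The next result contains the theorem stated in the introduction.

\begin{thrm}\label{thrm-main}
Let $D$ be a unital, simple, separable $C^*$-algebra which has a tracial state and satisfies $D\cong D\otimes\cZ$. The following are equivalent:
\begin{enumerate}[(i)]
 \item $D$ is nuclear and satisfies the UCT;
 \item $D$ is the crossed product of a commutative $C^*$-algebra by a twisted partial action of a countable amenable group;
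 \item $D\cong C(X)\rtimes_\theta G$ for a free minimal partial action $\theta$ of $G$ on a compact metrizable space $X$.
\end{enumerate}
\end{thrm}
\begin{proof}
Obviously (iii) implies (ii). An algebra as in (ii) is the cross-sectional algebra of a Fell bundle over an amenable group with commutative unit fibre, so it is nuclear~\cite[Chapters 20, 25]{Ebook}. It is also the $C^*$-algebra of a twist over the groupoid of the underlying partial action, so it satisfies the UCT by~\cite{BL}. Thus (ii) implies (i).

Assume (i). By Theorem~\ref{thrm-range} there is a simple algebra $A=C(X')\rtimes W$, given by a free partial action, with the same invariant as $D$. It is nuclear and satisfies the UCT by (P3). The algebra $A\otimes\cZ$ is then classifiable, and it has the same invariant as $A$, because $\bbC\to\cZ$ is a $KK$-equivalence and $\cZ$ has a unique tracial state~\cite{JS}. Hence $D\cong A\otimes\cZ$.

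By Theorem~\ref{thrm-DPS}, $\cZ$ is the crossed product by a free partial action of $\bbZ$ on $P_0$. By (P1), $A\otimes\cZ$ is the crossed product by the product partial action of $W\times\bbZ$ on $X'\times P_0$. This action is free, and it is minimal since $D$ is simple.
\end{proof}

The equivalence of (ii) and (iii) says that, within this class of algebras, a twisting partial $2$-cocycle can always be removed at the price of changing the partial action. Cohomologically non-trivial twistings thus produce no new algebras there, in contrast with the non-simple examples of~\cite{BS}.

\begin{cor}\label{cor-groupoid}
Every unital classifiable $C^*$-algebra is the $C^*$-algebra of an \'etale groupoid, with no twist. In the stably finite case the groupoid can be chosen to be principal, so that the algebra has a $C^*$-diagonal with trivial twist.
\end{cor}
\noindent Indeed, the stably finite case follows from Theorem~\ref{thrm-main} and (P1), since the groupoid of a free partial action is principal. The purely infinite case is proved in~\cite{CFH}.

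\begin{rem}
Let $\mathcal S(G)$ be Exel's inverse monoid, whose actions correspond to the partial actions of $G$~\cite{E1} and through which partial cohomology is computed in~\cite{DK}. By~\cite{EV}, Theorem~\ref{thrm-main} also presents every unital stably finite classifiable algebra as the crossed product of a commutative $C^*$-algebra by an action of the single inverse monoid $\mathcal S(G)$.
\end{rem}

\end{document}
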